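\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\a}{\alpha}
\renewcommand{\H}{\mathcal{H}}
\renewcommand{\L}{\mathcal{L}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\diag}{\operatorname{diag}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\title[Optimal gain of regularity]
{The optimal gain of regularity for\\ water waves with surface tension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The smoothness acquired by localized initial data is determined, up to an
additive constant, for two-dimensional capillary waves on water of infinite
depth. If the tangent angle of the initial surface lies in $H^s$ and decays
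fast enough, and the velocity satisfies the matching condition, then at every
nonzero time the solution lies in $H^{8s-C}_{\rm loc}$. Earlier results reach
about $3s/2$ and $2s$. The factor $8$ is optimal: for generic small, rapidly
decaying data, and at generic times, the tangent angle belongs to $H^{8s+C}$ on
no interval. In particular, infinite gain of regularity fails. The obstruction
is a five-wave resonance which sends a wave back toward the origin.
\end{abstract}

\maketitle

\section{Introduction}

Surface tension makes short water waves outrun long ones, so a localized
disturbance should lose its roughness to spatial infinity at once.
Christianson, Hur and Staffilani \cite{CHS} and Alazard, Burq and Zuily
\cite{ABZ} proved a gain of $1/4$ derivative on average in time. Hur \cite{Hur}
and later Zhu \cite{Zhu} obtained many derivatives at each fixed time, but only
a number proportional to the regularity assumed. For equations of Korteweg--de
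Vries type, by contrast, rapidly decaying data of a fixed finite regularity
become $C^\infty$ \cite{CKS}. This \emph{infinite gain of regularity} is named
in \cite{Hur} as a desirable conclusion for water waves, and is left open.

We show that it is false, and we find what replaces it. Localized data of
regularity $s$ yield solutions of local regularity $8s-C$, and in general not
$8s+C$. The precise statements are Theorems \ref{T:gain} and \ref{T:limit}.

\subsection*{Formulation}
As in \cite{Hur}, the fluid is two-dimensional, irrotational and infinitely
deep, and gravity is neglected. We parametrize the surface conformally by
$\a\in\R$; it need not be a graph. The unknowns are the tangent angle $\theta$
and the derivative $w$ of the velocity potential on the surface. The linear
part of the problem is $\theta_t=|D|w$, $w_t=\theta_{\a\a}$. A wave of
frequency $\lambda$ therefore moves at the speed $\frac32\lambda^{1/2}$.

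\subsection*{Earlier gains of regularity}
The main theorem of \cite{Hur} assumes $(\a\p_\a)^{j}\theta_0\in H^{k-j+9/2}$
for $0\le j\le k$, and a like condition on the velocity. It concludes that
$\theta(t)\in H^{3k/2+9/2}_{\rm loc}$. However fast the data decay, it thus
takes regularity $s$ to about $3s/2$. Zhu \cite{Zhu} treats gravity-capillary
waves of finite depth in any dimension, and proves a microlocal smoothing
effect under a nontrapping condition. The gain is limited by the remainder in
the paralinearization, and regularity $s$ is taken to about $2s$.

Both works also give explicit rates of gain per power of decay. We do not
improve those rates. Our subject is the total gain available to sufficiently
localized data. The additive constants are not optimized, so the results are
informative for large $s$.

\subsection*{Why the factor is eight}
The following heuristic guides the proofs. Suppose four waves of frequency
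about $\lambda$ start at unit distances from each other and meet at a distant
point $x$. Their frequencies then differ by the fraction $\eta\sim1/x$. They
resonate with a fifth wave of frequency $\nu\sim\eta^2\lambda$ which runs
backward. It reaches the origin at a time of order one when $x\sim\nu^{1/2}$,
that is, when $\lambda\sim\nu^2$. Its size is $\lambda^{-4s}=\nu^{-8s}$, up to
a fixed power of $\nu$.

To prove the gain we must show that no interaction is more efficient. Nonlocal
interactions matter here. Two opposing waves produce an oscillation which is
felt far away, as in the theory of microseisms \cite{LH}, and this can force a
distant pair of waves to radiate. Lemma \ref{L:interaction} bounds this
mechanism by the same exponent.

\subsection*{Remarks upon the method}
We expand the solution about a mollification of itself and follow each term in
the phase space over $(t,\a)$. The scaling vector field is the main tool of
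\cite{Hur}. Here it propagates single waves, and a finite-dimensional lemma
controls their interactions. The analysis by position and frequency together is
in the spirit of space-time resonances \cite{GMS}. The linear theory uses
Alinhac's good unknown (see \cite{AM}) and the curvature correction to the
energy found in \cite{Hur}. Our pair of theorems is analogous to Beals' sharp
$3s$ theorem for semilinear wave equations \cite{Be}.

Five-wave resonances of capillary waves were observed by Ricard and Falcon
\cite{RF}. For gravity waves, interaction coefficients of this order are
computed in \cite{DLZ,ACUZZ}. We prove that the capillary coefficient is not
identically zero by factoring it at a complex pole, a device borrowed from the
theory of scattering amplitudes \cite{BCFW}.

\section{Formulation and preliminaries}

The equations are recorded, and the notation for estimates with a large
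parameter is fixed. The class of functions about which we linearize is
described.

\subsection{Formulation}
Let $z(t,\cdot)$ map the lower half plane conformally onto the fluid, with
$z_\a\to1$ and $z_t\to0$ at infinity. On the real line write
$z_\a=e^{\ell+i\theta}$ and $w=\psi_\a$, where $\psi$ is the potential. Let
$D=-i\p$, $\H=-i\sgn D_\a$ and $\tilde w=\H w$. The tangential and normal
velocities are $e^{-\ell}w$ and $e^{-\ell}\tilde w$. Since $\log z_\a$ and
$z_t/z_\a=b+ia$ are holomorphic,
\[
\ell=\H\theta,\qquad a=e^{-2\ell}\tilde w,\qquad b=\H a .
\]
With unit surface tension, the kinematic condition and Bernoulli's law give
\begin{equation}\label{E:ww}
\theta_t=a_\a+a\ell_\a+b\theta_\a,\qquad
w_t=\p_\a\Big(e^{-\ell}\theta_\a+bw+\tfrac12e^{-2\ell}(\tilde w^2-w^2)\Big).
\end{equation}
We abbreviate this as $U_t=F(U)$, where $U=(\theta,w)$. The Hilbert transform
of the first equation is
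\begin{equation}\label{E:ell}
\ell_t=b_\a+b\ell_\a-a\theta_\a .
\end{equation}
The system is reversible in time, and it is invariant under
\begin{equation}\label{E:scaling}
U\mapsto U^\varsigma(t,\a)=(\theta,e^{\varsigma/2}w)(e^{3\varsigma/2}t,e^\varsigma\a).
\end{equation}

Put $X^s=H^s\times H^{s-1/2}$ and $\|\cdot\|=\|\cdot\|_{X^{1/2}}$. Let
$\mathcal D^s$ be the Fr\'echet space of real $U_0$ with
$\jp\a^kU_0\in X^s$ for all $k$ and $\int U_0\,d\a=0$. For such data the
Fourier transforms of $z_\a-1$ and $w$ are $O(|\xi|)$ at $\xi=0$. Hence
$(z-\a,\psi)\in X^{s+1}$ for a suitable choice of additive constants.

The following existence theorem is needed only for the counterexample.

\begin{theorem}[{\cite{ABZ}; \cite[Theorems 1--3]{IT}}]\label{T:lwp}
Let $s\ge3$ be an integer. If $(z-\a,\psi)$ initially lies in $X^{s+1}$ and is
small in $X^4$, then there is a unique solution for $|t|\le2$. Its $X^{s+1}$
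norm is bounded in terms of that of the data. The smallness condition does not
depend on $s$.
\end{theorem}

\subsection{Conventions}\label{SS:conv}
Functions will depend on a large parameter $\mu$, and $\epsilon>0$ is small. We
write $A\lesssim B$, or $A=O(B)$, if $|A|\le C'\mu^{C\epsilon}B$, where $C'$ is
independent of $\mu$ and $C$ is independent of $\mu$ and $\epsilon$. We write
$A\approx B$ if $A\lesssim B\lesssim A$. We write $A\gg B$ if
$A\ge\mu^{C\epsilon}B$ with $C$ large compared with the exponents accumulated
so far. Each argument compares boundedly many quantities. By the pigeonhole
principle we may therefore assume that any two of them satisfy $A\lesssim B$ or
$A\gg B$. Bounds written with $\le$ contain no hidden power of $\mu$.

Let $Z^k$ denote any product of $k$ of the fields $\p_t$, $\p_\a$, $\a\p_\a$. A
function $u$ is \emph{tempered} if
$\|Z^ku\|_{L^\infty L^2}\le C_k\mu^{C(1+k)}$ for all $k$. It is
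\emph{negligible} if, in addition, $\|u\|_{L^\infty L^2}\le C_k\mu^{-k}$ for
all $k$. By interpolation every $Z^ku$ is then negligible. A function is
\emph{concentrated} in a region of positions or frequencies if a smooth cutoff
to the complement makes it negligible.

Operators $Y_1,Y_2,\dots$ \emph{cost} $\rho_1,\rho_2,\dots$ on $u$ if every
product of $k$ of the $\rho_i^{-1}Y_i$, applied to $u$, has norm at most
$C_k\mu^{C+Ck\epsilon}$. If $Y=\p_t-i\tau_0$ costs $\rho$, then the
Landau--Kolmogorov inequalities give
\begin{equation}\label{E:interp}
\sup_t\|Yu\|\lesssim\rho\sup_t\|u\|+O(\mu^{-\infty})
\end{equation}
on time intervals of length at least $1/\rho$. The same holds for spatial
derivatives. A series whose successive terms gain a factor $\mu^{-\epsilon}$ is
summed asymptotically, modulo negligible functions.

\subsection{Backgrounds}
Fix a large absolute integer $s_0$. A \emph{background at scale} $K\ge1$ is a
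real function $\bar U$, on a bounded time interval, such that
\begin{equation}\label{E:bg}
\|Z^k\bar U\|_{L^\infty L^2}+\|Z^k(\a\H\bar\theta_t)\|_{L^\infty L^2}
\le C_kK^{(k-s_0)_+}\qquad(k\ge0).
\end{equation}
It need not solve \eqref{E:ww}. We drop the bars from functions built from
$\bar U$ by products, exponentials, derivatives and $\H$, and call these
functions \emph{coefficients}. Since $\H$ commutes with $Z$, each coefficient
is a constant plus a function obeying the first bound in \eqref{E:bg}, with
$s_0$ lowered by a bounded amount. Set
\[
E=e^{-\ell},\quad \kappa=E\theta_\a,\quad q_0=E^2w-b,\quad
x=\int_0^\a e^\ell\,d\a',\quad q=x_t+q_0x_\a .
\]
Thus $x$ is the arclength of the background. In the coordinates $(t,x)$ the
fields $E\p_\a$ and $\p_t+q_0\p_\a$ become $\p_x$ and $\p_t+q\p_x$. Let $\H_x$
be the Hilbert transform in $x$. An operator $\mathcal R$ is \emph{smoothing}
if $\|\p^i\mathcal R\p^j\|_{L^2\to L^2}\le C_{ij}K^{(i+j-4)_+}$. Such an
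operator is negligible on functions concentrated at frequencies $\gg K$.

\begin{lemma}[Coefficients and commutators]\label{L:coef}
The functions $x_t$ and $q$ are bounded, and
$|q_x|+|\kappa|\le C\jp x^{-3/2}$. These bounds persist under $Z^k$, with the
factor $C_kK^{(k-4)_+}$. The operators $\H-\H_x$ and $[\H,c]$, where $c$ is a
coefficient, are smoothing.
\end{lemma}

\begin{proof}
If $u,u_\a,\a u_\a\in L^2$, then $|u|\le C\jp\a^{-1/2}$. Hence $\ell_t$,
$\ell_\a$, $\theta_\a$ and $\p_\a q_0$ are bounded by $C\jp\a^{-3/2}$. The
first assertions follow, because $x_t=\int_0^\a\ell_te^\ell$ and
$q_x=\ell_t+q_0\ell_\a+\p_\a q_0$.

The Fourier kernel of $[\H,c]$ is supported where $|\xi|,|\xi'|\le|\xi-\xi'|$,
so this operator is smoothing. The kernel of $\H-\H_x$ is
$-\pi^{-1}\p_y\log Q$, where $Q=(\a(x)-\a(y))/(x-y)$ is bounded above and
below. For $i+j\ge1$, Plancherel's theorem gives
\[
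\|\p_x^i\p_y^jQ\|_{L^2(\R^2)}\le C\|\a_x-1\|_{H^{i+j}} .
\]
Also $|\p_x^i\p_y^jQ|\le\|\p_x^{i+j+1}\a\|_{L^\infty}$. So the kernel and its
derivatives are Hilbert--Schmidt, with the required bounds.
\end{proof}

\section{Linearization and the main results}

The linearized operator is brought to a form whose principal part has constant
coefficients. The main results are stated, and the energy estimates common to
their proofs are established.

\subsection{Linearization}
Let $\L=\p_t-DF(\bar U)$. For a perturbation $W=(f,g)$ put
\[
\varpi=E(g-\Gamma f),\qquad \Gamma=w\H+\tilde w .
\]
We keep the letters $W$ and $\L$ after passing to the unknown $(f,\varpi)$ and
the coordinates $(t,x)$.

\begin{lemma}[Normal form]\label{L:normal}
In these variables
\begin{equation}\label{E:L}
\L=\p_t+q\p_x-\begin{pmatrix}0&|D|-\kappa\\ \p_x^2-\kappa|D|&0\end{pmatrix}
-\begin{pmatrix}B_{11}&0\\ B_{21}&B_{22}\end{pmatrix}-\mathcal R .
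\end{equation}
Here each $B_{ij}$ has the form $c+c'\H_x$ with coefficients $c,c'$, and
$\mathcal R$ is smoothing. If every $\H$ acting on $W$ is replaced by the same
constant $\mp i$, then \eqref{E:L} holds with $\H_x=\mp i$, $|D|=\mp i\p_x$ and
$\mathcal R=0$.
\end{lemma}

\begin{proof}
We compute modulo terms of the types $B_{ij}$ and $\mathcal R$, so that $\H$
commutes with coefficients. The variations of $a$ and $b$ are
$E^2\H g-2a\H f$ and $-E^2g+2af$. Put $\Gamma'=E^2(\tilde w\H-w)$. Then
$E^2\H\Gamma\equiv\Gamma'$ and
$\Gamma'\Gamma\equiv E^2((\tilde w^2-w^2)\H-2w\tilde w)$. The linearization of
\eqref{E:ww} reads
\begin{align*}
f_t&\equiv E\p_\a(E\H g)-E\kappa g-(q_0+\Gamma')f_\a,\\
g_t&\equiv\p_\a(Ef_\a)-\kappa\H f_\a+(\Gamma'-q_0)g_\a-\Gamma'\Gamma f_\a .
\end{align*}
Substitute $g=\tilde g+\Gamma f$. The first line becomes
\[
f_t+q_0f_\a\equiv E\p_\a(E\H\tilde g)-E\kappa\tilde g .
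\]
Hence $\Gamma f_t=\Gamma'\tilde g_\a-q_0\Gamma f_\a$ up to terms of order zero.
The second line then becomes
$\tilde g_t+q_0\tilde g_\a\equiv\p_\a(Ef_\a)-\kappa\H f_\a$. Now put
$\varpi=E\tilde g$ and use Lemma \ref{L:coef}. Smoothing terms arose only from
commuting $\H$ and from replacing it by $\H_x$, which proves the last
assertion.
\end{proof}

The transpose $\L^T$, taken with respect to $\iint W\cdot\phi\,dx\,dt$, again
has the form \eqref{E:L} in the unknown $(\phi_2,-\phi_1)$, up to an overall
sign. All linear results below therefore apply to it.

The symbol of the principal part of $\L$ is
\[
p(\tau,\xi)=\begin{pmatrix}i\tau&-|\xi|\\ \xi^2&i\tau\end{pmatrix}.
\]
At frequency $\xi$ we measure vectors by $(|\xi||f|^2+|\varpi|^2)^{1/2}$. In
this norm $p$ is skew-Hermitian, with eigenvalues $i(\tau\pm|\xi|^{3/2})$. We
parametrize the characteristic set by
\begin{equation}\label{E:char}
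\xi=\iota r^2,\qquad\tau=-\iota r^3,\qquad\iota=\pm1,\quad r\in\R ;
\end{equation}
the group velocity is $\frac32r$. With $M_1=\diag(0,\frac12)$ and
$M_2=\diag(\frac32,2)$, scale invariance takes the form
\begin{equation}\label{E:euler}
(\tfrac32\tau\p_\tau+\xi\p_\xi)p=M_2p-pM_1 .
\end{equation}

\subsection{Statement of the main results}
In both theorems $s_1$ and $C$ are absolute constants, and $s\ge s_1$ is an
integer.

\begin{theorem}[Eightfold gain]\label{T:gain}
There is $k=k(s)$ with the following property. Let
$U\in L^\infty((-T,T);X^s)$ solve \eqref{E:ww}. Suppose that
$U(0)=U^\sharp+U^\flat$, where
\[
\jp\a^kU^\sharp\in X^s\qquad\text{and}\qquad
(\a\p_\a)^jU^\flat\in H^\infty\quad\text{for all }j\ge0 .
\]
Then $U(t)\in H^{8s-C}_{\rm loc}(\R)$ whenever $0<|t|<T$.
\end{theorem}

No smallness is assumed. The term $U^\flat$ allows smooth tails with algebraic
decay. The theorem applies in particular to all data in $\mathcal D^s$.

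\begin{theorem}[No larger gain]\label{T:limit}
There are an open neighborhood $\mathcal B$ of $0$ in $\mathcal D^s$ and a
residual subset of $\mathcal B$ with the following property. For data in this
subset, and for a residual set of times $t\in(0,1)$, the function $\theta(t)$
does not belong to $H^{8s+C}(\mathcal I)$ for any open interval
$\mathcal I\neq\emptyset$.
\end{theorem}

A conformal map is smooth up to any smooth arc of the boundary. The surfaces in
Theorem \ref{T:limit} are therefore nowhere $C^\infty$. So no finite amount of
initial regularity, even with smallness and rapid decay, yields infinite gain.

\subsection{Energy estimates}
We write $\L^{-1}G$ for the solution of $\L W=G$ with $W(0)=0$.

\begin{lemma}[The linear flow]\label{L:energy}
Let $\bar U$ be a background at scale $K$, and let $\nu\ge K$.

{\rm(a)} The Cauchy problem for $\L W=G$ is well posed. For $m\in\R$,
\[
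\sup_t\|\jp{D/\nu}^mW\|\le C_m\Big(\|\jp{D/\nu}^mW(t_0)\|
+\int\|\jp{D/\nu}^mG\|\,dt\Big),
\]
with $C_m$ independent of $K$ and $\nu$, in either set of variables.

{\rm(b)} If $\p_\a$ and $\a\p_\a$ cost $\nu$ and $\nu^{3/2}$ on the data and on
$G$, then they do so on $W$. In particular temperedness is preserved.

{\rm(c)} If the data and $G$ are concentrated in $|\xi|\lesssim\nu$, or in
$|\xi|\approx\nu$ with $\nu\gg K$, then so is $W$.
\end{lemma}

\begin{proof}
Since $\L$ is real, we may take $W$ real. For $A$ large, the quantity
\[
\mathcal E=\||D|^{1/2}f\|_{L^2}^2+\|\varpi\|_{L^2}^2+2\int\kappa f^2\,dx
+A\|\jp D^{-1/2}f\|_{L^2}^2
\]
is equivalent to $\|W\|^2$. In $\frac12\frac d{dt}\mathcal E$ the terms coming
from $|D|\varpi$ and $f_{xx}$ cancel. The two terms in \eqref{E:L} that contain
$\kappa$ give $-2\int\kappa\varpi|D|f$. The third term of $\mathcal E$ gives
$2\int\kappa f|D|\varpi$. Their sum is bounded by $C\mathcal E$, since
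$[|D|,\kappa]$ is bounded on $L^2$. The transport terms are bounded by
$C\mathcal E$ after integration by parts, with constants that involve $q$ and
$q_x$. The remaining terms are bounded by
$C\mathcal E+C\mathcal E^{1/2}\|G\|$. This proves the estimate for $m=0$.

For $\Lambda(\xi)=\jp{\xi/\nu}^m$ we have
\[
|\Lambda(\xi)/\Lambda(\xi')-1|\le
C_m\frac{|\xi-\xi'|}{\nu+|\xi'|}\jp{(\xi-\xi')/\nu}^{|m|+1}.
\]
By Schur's test and \eqref{E:bg}, the operator $\Lambda(D)\L\Lambda(D)^{-1}-\L$
is uniformly bounded on $X^{1/2}$. This proves the estimate for all $m$. The
changes of variable and unknown preserve these norms, by the chain rule,
duality and interpolation. Existence follows from the estimate for $\L^T$.

For (b), commute $(\a\p_\a)^k$ with $\p_t-DF(\bar U)$. The $j$-fold commutator
has order $3/2$ on the scale $X^m$, and its coefficients have size at most
$CK^{j-1}$. It thus costs $K^{j-1}\nu^{3/2}\le\nu^{3j/2}$. Now use (a) and
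induction on $k$, for all $m\ge0$ at once. Time derivatives are obtained from
the equation.

For (c), use (a) with the weights $\jp{D/\nu}^m$ and $\jp{D/K}^{-m}$, and let
$m\to\infty$.
\end{proof}

\begin{lemma}[Stability and scaling]\label{L:stab}
Let $U$ be a solution bounded in $X^s$.

{\rm(a)} If $\frac12\le m\le s-s_0$ and $U'$ is bounded in $X^{m+s_0}$, then
\[
\sup_t\|U-U'\|_{X^m}\le C\Big(\|(U-U')(0)\|_{X^m}
+\int\|U'_t-F(U')\|_{X^m}dt\Big).
\]

{\rm(b)} If $U(0)$ is as in Theorem \ref{T:gain}, with $k\ge s$, then $Z^jU$
and $Z^j(\a\ell_t)$ are bounded in $L^2$ on compact time intervals, for
$j\le s/4$.
\end{lemma}

\begin{proof}
The proof of Lemma \ref{L:energy}(a) with $\nu=1$ uses only $m+s_0$ unweighted
derivatives of the background, and the boundedness of $x_t$. For a solution,
$x_t$ is bounded because \eqref{E:ell} gives
$(e^\ell)_t=(be^\ell)_\a-ae^\ell\theta_\a$. So the estimate holds in $X^m$ for
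the linearization at $U$. With $V=U'-U$, the quadratic remainder is bounded in
$X^m$ by
\[
C\|V\|_{X^3}\|V\|_{X^{m+2}}\le C\|V\|_{X^m}\|V\|_{X^{m+5}} .
\]
Gronwall's inequality proves (a).

The data of the solutions $U^\varsigma$ in \eqref{E:scaling} are $C^j$ in
$\varsigma$, with values in $X^{s-j}$. The $j$-th formal derivative in
$\varsigma$ solves the linearized equation. Its source is a sum of multilinear
expressions in the lower derivatives, with a loss of at most two spatial
derivatives. By induction it lies in $X^{s-s_0-2j}$. Part (a), applied to the
Taylor polynomials in $\varsigma$, shows that the formal derivatives are the
true ones. This controls the powers of $\frac32t\p_t+\a\p_\a$. The equation
controls $\p_t$, and \eqref{E:ell} controls $\a\ell_t$.
\end{proof}

\section{Gain of regularity}

Theorem \ref{T:gain} is proved. The solution is expanded into multilinear
terms, and these are decomposed in phase space. The propagation and the
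interaction of the pieces are then analyzed separately.

Fix $0<t_0<T'<T$. We work on $|t|\le T'$, and decrease $T'$ slightly at each of
finitely many steps. Formulas are written for $t\ge0$; the case $t\le0$ is
symmetric. Let $\mu$ be a large dyadic number, and set
\[
K=\mu^{1/2},\qquad N=\mu^{3/2}.
\]
The number $\epsilon$ is chosen last, depending only on $s$. We take
$k\ge8s/\epsilon$.

\subsection{Expansion in trees}
For a bump function $\varphi$ on $\R^3$ with integral one, let
\[
\Phi u(t,\a)=\int u(t+y_1,e^{y_2}\a+y_3)K^3\varphi(Ky)\,dy,\qquad
\bar U=U-(1-\Phi)^{\lfloor s/5\rfloor}U .
\]
The fields $Z$ generate the group over which $\Phi$ averages. So each factor
$1-\Phi$ gains $K^{-1}$ at the price of one $Z$. Each $Z$ applied to $\Phi u$
may be put on the kernel at the price of $K$. Also $\Phi$ commutes with $\H$
and $\p_t$. By Lemma \ref{L:stab}(b), $\bar U$ is a background at scale $K$.
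Both $W=U-\bar U$ and $G_0=F(\bar U)-\bar U_t$ are at most $C\mu^{-s/11}$ in
$X^3$. Moreover
\[
\L W=G_0+\sum_{j=2}^{s}\N_j(W,\dots,W)+O(\|W\|_{X^3}^{s+1}).
\]
Here $\N_j$ is $j$-linear. It is built from products, derivatives, coefficients
and $\H$, and it is bounded from $(X^3)^j$ to $X^{1/2}$.

Cut $U^\sharp$ off smoothly to $|\a|\le\mu^\epsilon$, and call the result
$U^\sharp_\mu$. With $P_\lambda$ the Littlewood--Paley projections,
\[
W(0)=W_0+\sum_{\mu<\lambda\le\mu^8}P_\lambda U^\sharp_\mu+O(\mu^{8-8s}),
\qquad W_0=U^\flat+P_{\le\mu}U^\sharp_\mu-\bar U(0).
\]
The \emph{smooth leaf} is the solution of the linear equation with source $G_0$
and data $W_0$. The \emph{rough leaf of frequency} $\lambda$ is the homogeneous
solution with data $P_\lambda U^\sharp_\mu$. A \emph{tree} is a leaf, or an
expression $\L^{-1}\N_j(\T_1,\dots,\T_j)$ in which the $\T_i$ are trees. Its
\emph{weight} $\Pi$ is the product of the frequencies of its rough leaves,
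counted with multiplicity.

\begin{lemma}[Reduction to trees]\label{L:trees}
Up to an error $O(\mu^{320-8s})$ in $X^{1/2}$, the function $W$ is a sum of at
most $(\log\mu)^{C(s)}$ trees of weight $\Pi\le\mu^8$. Each has at most $C(s)$
leaves.
\end{lemma}

\begin{proof}
By Lemma \ref{L:energy}(c), trees are concentrated in $|\xi|\lesssim\mu^8$. So
passing from $X^{1/2}$ to $X^3$ loses a factor $\mu^{20}$. A tree has fewer
than twice as many proper subtrees as leaves. Its norm is therefore bounded by
the product of the norms of its leaves, each multiplied by $\mu^{40}$. For
large $s$ this gives $\|\T\|\lesssim\min(\mu^{-50},\Pi^{40-s})$.

Let $W^j$ be the Picard iterates for the truncated equation and data. They are
sums of trees. Since $W$ is bounded in $X^s$,
\begin{align*}
\|W-W^j\|_{X^3}&\lesssim\mu^{20}\|W-W^j\|+\mu^{24-8s},\\
\|W-W^{j+1}\|&\lesssim\mu^{-30}\|W-W^j\|_{X^3}+\mu^{8-8s},
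\end{align*}
with suprema in time understood. Hence $\|W-W^s\|\lesssim\mu^{8-8s}$. Finally
discard the trees with $\Pi>\mu^8$.
\end{proof}

Suppose that one of the remaining trees has a leaf of frequency
$\lambda\gg\mu^4$. Then all its other leaves have frequency $\ll\lambda$. By
Lemma \ref{L:energy}(c) and induction, the tree is concentrated in
$|\xi|\approx\lambda$. We set these trees aside. Until Section \ref{SS:end},
all leaves have frequency $\lesssim\mu^4$.

Since $N^4=\mu^6$ and rough leaves have frequency greater than $\mu$, we have
the following.
\begin{equation}\label{E:five}
\parbox{0.8\textwidth}{A tree with four leaves of frequency at least $N$ has at
most five rough leaves.}
\end{equation}

\subsection{Atoms and tails}
We resolve space-time at the scales
\[
h_t=N^{-1}(t^2+\mu^{-10})^{1/2},\qquad h_x=N^{-1}(x^2+\mu)^{1/2}.
\]
Note that $t/h_t\le N$, $|x|/h_x\le N$ and $1/h_x\le\mu\le N\le C/h_t$. A
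\emph{box} is a rectangle whose sides are comparable to $h_t$ and $h_x$ at its
center. An \emph{amplitude} is a function on which $h_t\p_t$ and $h_x\p_x$ cost
$1$. Equivalently, in the coordinates $(t,\a)$, the fields $h_t\p_t$, $\p_\a$
and $\a\p_\a$ cost $1$, $\mu$ and $N$. Amplitudes are thus preserved by
products, derivatives, coefficients and $\H$.

A \emph{tail} with label $(t_1,\tau)$ is a function $e^{i\tau t}A$, where the
amplitude $A$ is supported in $|t-t_1|\le Ch_t$. An \emph{atom} with label
$(t_1,x_1,\tau,\xi)$ is a function
\[
e^{i\tau t+i\xi(x-c(t))}A,\qquad c'(t)=q(t,x_1),
\]
where the amplitude $A$ is supported in a box centered at $(t_1,x_1)$. An atom
with $|\xi|\lesssim1/h_x$ is a tail, and we count it as such. Hence atoms have
$|\xi|\gg1/h_x$. To a label $(t,x,\tau,\xi)$ we associate
\[
\beta=h_t^{-1}+|\xi|^{1/2}h_x^{-1}+|\xi|h_x\jp x^{-3/2}.
\]

\begin{lemma}[Elliptic inversion]\label{L:elliptic}
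The following hold modulo negligible functions.

{\rm(a)} On an atom, $\H$ acts as the constant $-i\sgn\xi$.

{\rm(b)} An atom with $|\xi|\ge\mu^{-1}$ and
$\big||\tau|-|\xi|^{3/2}\big|\gg\beta$ is the image under $\L$ of an atom with
the same label and support.

{\rm(c)} A tail with $|\tau|\gg1/h_t$ is the image under $\L$ of a tail with
the same label and support in time. If $|\tau|\lesssim1/h_t$, then $\L^{-1}$
takes the tail to a sum of tails with $\tau=0$.
\end{lemma}

\begin{proof}
(a) Take the Fourier transform in $\a$ at a frequency $\xi'$ with
$\xi\xi'\le0$. The phase has derivative at least $c(|\xi|+|\xi'|)$. Each
integration by parts gains $(h_x(|\xi|+|\xi'|))^{-1}$.

(b) By (a) and Lemma \ref{L:normal}, $\L$ acts on the amplitude as
$p(\tau,\xi)$ plus a differential operator. This operator costs $\beta$. The
first two terms of $\beta$ account for derivatives of the amplitude, for
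$\kappa$ and for the $B_{ij}$. The third accounts for $\xi(q-c')$, by Lemma
\ref{L:coef}. Now sum the Neumann series.

(c) Measure amplitudes by $\mu^{1/2}\|f\|_{L^2}+\|g\|_{L^2}$. Then $DF(\bar U)$
costs $\mu^{3/2}\lesssim1/h_t$. The first assertion follows from a Neumann
series in $1/\tau$. The second follows from Lemma \ref{L:energy}(b) with
$\nu=\mu$, the equation, and a partition of unity in time.
\end{proof}

\subsection{Propagation of waves}
A \emph{wave} is a label with $1/h_x\ll|\xi|\lesssim\mu^4$ and
$\big||\tau|-|\xi|^{3/2}\big|\lesssim1/h_t$. We attach to it $\iota$ and $r$ by
\eqref{E:char}, after changing $\tau$ by $O(1/h_t)$. The symbol of the scaling
field $S=\frac32t\p_t+x\p_x$ is $i\sigma$, where
\[
\sigma=x\xi+\tfrac32t\tau=\xi(x-\tfrac32tr)+O(N).
\]
Here $x-\frac32tr$ is the position of the ray at time zero. Put
\[
d=N+|\xi|+t|\xi|^{3/2}/N .
\]
A wave is \emph{direct} if $|\sigma|\lesssim d$. It is \emph{scattered} if
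$d\ll|\sigma|\lesssim\mu|\xi|^{1/2}$. In either case it is \emph{admissible}.

An admissible wave satisfies
\begin{equation}\label{E:adm}
|\xi|\gg\mu,\qquad t|r|\lesssim|x|+\mu^{1/2},\qquad
|x|\lesssim t|r|+\mu^{1/2}.
\end{equation}
Indeed, $|\xi|\lesssim\mu$ would give $|\sigma|+t|\tau|\lesssim N$, hence
$|x\xi|\lesssim N$ and $|\xi|\lesssim1/h_x$. The other two bounds follow from
$|x-\frac32tr|\lesssim\mu^{1/2}+t|r|/N$.

The last two bounds in \eqref{E:adm}, together with $|r|\lesssim\mu^2$, imply
\begin{equation}\label{E:blur}
\beta\lesssim1/h_t,\qquad|\xi|h_x+|\xi|^{3/2}h_t\lesssim d .
\end{equation}
For the third term of $\beta$, note that $|x|\lesssim\mu^2$, so that
\[
h_tr^2h_x\jp x^{-3/2}\lesssim N^{-2}|r|(x^2+\mu)\jp x^{-3/2}
\lesssim\mu^{-3}\cdot\mu^2\cdot\mu=1 .
\]

\begin{lemma}[Propagation]\label{L:prop}
Let $W=\L^{-1}G$, where $G$ is an atom whose label is an admissible wave with
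$|\xi|=\lambda$. Alternatively, let $W$ be a rough leaf of frequency
$\lambda\gg\mu$. Modulo a negligible function, $W$ is a sum of at most $\mu^C$
atoms, whose labels are admissible waves with $|\xi|\approx\lambda$. They are
all direct, unless the label of $G$ is scattered.
\end{lemma}

\begin{proof}
Let $t_1,\sigma_1,d_1$ refer to the label of $G$. For a leaf put
$t_1=\sigma_1=0$ and $d_1=N+\lambda$. By Lemma \ref{L:energy}, $W$ is tempered
and concentrated in $|\xi|\approx\lambda$. So $\mathcal R$ may be dropped from
\eqref{E:L}. Since $x\p_x$ costs a power of $\mu$, it also follows that $W$ is
concentrated in $|x|\le\mu^C$.

By \eqref{E:blur}, $S-i\sigma_1$ costs $d_1$ on $G$. At $t=0$ the field $S$
reduces to $x\p_x$, which costs $\lambda$ on the data of a leaf. By
\eqref{E:euler}, the operation
\[
\L\mapsto\L(S+M_1)-(S+M_2)\L
\]
annihilates the principal part of $\L$. Its $j$-th iterate has order one on the
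scale $X^m$, with coefficients of size at most $CK^{j-1}$. That iterate costs
$\lambda K^{j-1}\le d_1^j$. Apply Lemma \ref{L:energy}(a) to
$(S+M_1-i\sigma_1)^jW$ and use induction on $j$. We find that
\begin{equation}\label{E:S}
S-i\sigma_1\ \text{ costs }\ d_1\ \text{ on }W .
\end{equation}

Take a partition of unity $\sum\chi^2=1$ subordinate to boxes. Expand each
$\chi W$ in a Fourier series in $(t,x-c(t))$. This writes $W$ as a sum of
atoms, whose coefficients are pairings of $W$ with atoms. A coefficient is
negligible unless its label satisfies $t\gtrsim t_1$ or $t_1\le\mu^{-5}$,
together with $|\xi|\approx\lambda$ and
\begin{equation}\label{E:two}
|\sigma-\sigma_1|\lesssim d_1+\lambda h_x+|\tau|h_t,\qquad
\big||\tau|-|\xi|^{3/2}\big|\lesssim\beta .
\end{equation}
The first bound follows from \eqref{E:S} by integration by parts. If the second
fails, Lemma \ref{L:elliptic}(b) for $\L^T$ turns the coefficient into a
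pairing of $G$ with an atom of the same label. For a leaf there is no source.
Otherwise the pairing is negligible, because either the supports are disjoint
or the phase is nonstationary. Temperedness makes the discarded coefficients
summable.

Now $\sigma=\xi(x-\frac32tr)+O(t\beta)$, and
$t\beta/\lambda\lesssim N/\lambda+t|r|\mu/\lambda+h_x$. So \eqref{E:two} gives
\[
|x-\tfrac32tr|\lesssim\mu^{1/2}+|x|/N+t|r|(\mu/\lambda+1/N).
\]
Since $\lambda\gg\mu$, we obtain \eqref{E:adm} and hence \eqref{E:blur}. The
label is therefore a wave, and $|\sigma-\sigma_1|\lesssim d$.
\end{proof}

\subsection{Interaction of waves}
We must record how atoms and tails are assembled. A \emph{configuration} in a
tree is a finite family of admissible waves $(t_j,x_j,\tau_j,\xi_j)$, attached
to pairwise disjoint subtrees, with two properties:
\begin{itemize}
\item the subtree of each wave has a rough leaf of frequency $\gtrsim|\xi_j|$;
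\item the subtree of a scattered wave has four leaves of frequency at least
$N$.
\end{itemize}
In particular
\begin{equation}\label{E:budget}
\prod_j|\xi_j|\lesssim\mu^8 .
\end{equation}

An atom or tail \emph{has} this configuration if all the $t_j$ are within
$O(h_t)$ of its time, $\tau=\sum\tau_j+O(1/h_t)$, and the waves fall into
\emph{clusters} as follows. The positions in a cluster agree within $O(h_x)$.
An atom has a distinguished nonempty cluster at its own position, the
\emph{root}, and $\xi=\sum_{\rm root}\xi_j+O(1/h_x)$. Every other cluster
satisfies $|\sum\xi_j|\lesssim1/h_x$, with $h_x$ evaluated at that cluster. A
tail has no root.

As the implied exponents grow, a wave may cease to satisfy $|\xi_j|\gg1/h_x$.
It then has $|\tau_j|\lesssim1/h_t$, and we delete it.

\begin{lemma}[Interaction]\label{L:interaction}
Suppose that an atom has a configuration and that its label is a wave. Then
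this wave is admissible. If it is scattered, the tree has four leaves of
frequency at least $N$.
\end{lemma}

\begin{proof}
By \eqref{E:blur} we may move all the waves to the time $t$ of the label, and
move those of each cluster to one point. We may also put them, and the label,
exactly on the characteristic set. Let $\tau'$ be the sum of the $\tau_j$
outside the root. Then
\begin{equation}\label{E:add}
\sigma=\sum_{\rm root}\sigma_j+\tfrac32t\tau'+O(N).
\end{equation}

\smallskip\noindent
\emph{Case 1: all the waves are direct.} Call a wave \emph{high} if
$|\xi_j|\gg N$, and \emph{low} otherwise. By \eqref{E:budget} at most five
waves are high. A low wave has $|\sigma_j|\lesssim N$. A high wave has
\[
|x-\tfrac32tr_j|\lesssim1+t|r_j|/N .
\]
A cluster is \emph{low} if it has no high wave. Otherwise it is \emph{near} if
$|x|\lesssim1$, and \emph{far} if $|x|\gg1$. In a near cluster every wave has
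$t|r_j|\lesssim1$. Write $\xi^c,\tau^c$ for the sums over a cluster.

In a far cluster put $r_0=2x/(3t)$, so that $t|r_0|\gg1$. Its high waves have
\[
r_j=r_0\big(1+O(1/|x|+1/N)\big).
\]
Its low waves have $|r_j|\ll|r_0|$, hence $|x\xi_j|+t|\tau_j|\lesssim N$. If
the signs $\iota_j$ of the high waves do not sum to zero, then
$|\xi^c|\approx r_0^2$. Otherwise we call the cluster \emph{balanced}. It then
has $n=2$ or $n=4$ high waves, $|\xi^c|\ll r_0^2$, and
\begin{equation}\label{E:balanced}
\tau^c=-\tfrac32r_0'\xi^c+O\big(N/t+\mathbf 1_{n=4}|r_0|/t^2\big),
\qquad|r_0'|\approx|r_0| .
\end{equation}
For $n=2$ this is the mean value theorem. For $n=4$, \eqref{E:budget} gives
$|r_0|\lesssim\mu$, so that $r_j-r_0=O(1/t)$. We then sum, with signs, the
identity
\[
\tfrac32r_0r_j^2-r_j^3=\tfrac12r_0^3+O(|r_0|(r_j-r_0)^2).
\]

A cluster other than the root has $|x\xi^c|\lesssim N$ and $|\xi^c|\lesssim\mu$.
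There are three possibilities for it.
\begin{itemize}
\item It is low. Then $|\tau^c|\lesssim N/t$.
\item It is far. Then it is balanced, and
$|\tau^c|\lesssim N/t+\mathbf 1_{n=4}|r_0|/t^2$.
\item It is near. Then it has two high waves with $|r_j|\approx r_*$, where
$r_*$ is its largest $|r_j|$. Also $|\tau^c|\lesssim r_*^3$ and
$tr_*\lesssim1$.
\end{itemize}

Suppose first that some cluster other than the root is far with $n=4$. By
\eqref{E:five} the root is a single wave, say the first, and
$\xi=\xi_1+O(1/h_x)$. If $r$ and $r_1$ have the same sign, then \eqref{E:adm}
gives $\sigma=\sigma_1+O(N)$, and the label is direct. If they have opposite
signs, then
\[
|r_1|^3\lesssim N/t+|r_0|/t^2,\qquad|\sigma|\lesssim d+t|r_1|^3 .
\]
So the label is direct, or else
\[
|\sigma|/|r|\lesssim tr_1^2\lesssim(r_0^2/t)^{1/3}\lesssim|r_0|\lesssim\mu .
\]
In the latter event it is scattered, and there are four high waves.

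In the remaining situations $|\tau'|\lesssim N/t+r_*^3$. Here $r_*$ is the
largest value over the near clusters other than the root, and $r_*=0$ if there
are none. We consider the four kinds of root.

\emph{The root is low.} If $r_*=0$, then \eqref{E:add} gives
$|\sigma|\lesssim N$. If $r_*>0$, then $tN^{1/2}\lesssim1$. Hence $t|\tau|$ and
all $t|\tau_j|$ in the root are $O(N)$. So are the $|x\xi_j|$, and again
$|\sigma|\lesssim N$.

\emph{The root is near.} Then $|x|+t|r|\lesssim1$, so $|\sigma|\lesssim d$.

\emph{The root is far and not balanced.} Then $|\xi|\approx r_0^2$, and
$tr_*^3\lesssim r_*^2\lesssim r_0^2$. By \eqref{E:add}, $|\sigma|\lesssim d$.

\emph{The root is far and balanced.} Then $|\tau|=|\xi|^{3/2}\ll|r_0\xi|$. So
\eqref{E:balanced} gives
\[
|\sigma|\lesssim|x\xi|\lesssim N+tr_*^3+\mathbf 1_{n=4}|r_0|/t .
\]
If the label is not direct, then the term $N$ may be dropped, and there are at
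least four high waves. Since $|x|\approx t|r_0|$,
\[
\sigma^2/|\xi|\lesssim x^2|\xi|\lesssim|r_0|r_*+\mathbf 1_{n=4}r_0^2
\lesssim\mu^2 .
\]
The last step is \eqref{E:budget}, which gives $r_0^4r_*^4\lesssim\mu^8$, and
$r_0^8\lesssim\mu^8$ when $n=4$. So the label is scattered.

\smallskip\noindent
\emph{Case 2: some wave, say the first, is scattered.} By \eqref{E:five} there
is at most one other wave, and it is direct. A cluster other than the root
needs two waves, so the root is the only cluster. If $|\xi|\gtrsim|\xi_1|$,
then also $|\xi|\gtrsim|\xi_2|$, and \eqref{E:add} shows that the label is
admissible.

Suppose that $|\xi|\ll|\xi_1|$. Then $\iota_2=-\iota_1$ and
$|r_2|\approx|r_1|$. The first wave is not direct and the second is, so
$t|r_1-r_2|\gg N/r_1^2$. Now
\[
|\tau_1+\tau_2|=|r_1^3-r_2^3|\gtrsim r_1^2|r_1-r_2| .
\]
The right side is $\gg N/t\ge1/h_t$. It is also
$\gtrsim|r_1||\xi_1+\xi_2|\gg|\xi|^{3/2}$. This contradicts the assumption that
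the label is a wave.
\end{proof}

\subsection{Proof of Theorem \ref{T:gain}}\label{SS:end}
We claim that each tree under consideration is, modulo a negligible function, a
sum of at most $\mu^{C(s)}$ atoms and tails, all of which have configurations.
For the smooth leaf, and for rough leaves of frequency $\lesssim\mu$, this
follows from Lemma \ref{L:energy}(b). They are sums of tails with $\tau=0$ and
with empty configurations. For the other leaves it is Lemma \ref{L:prop}.

Suppose the claim holds for $\T_1,\dots,\T_j$. Derivatives, coefficients and
$\H$ preserve atoms and tails together with their labels. In a product we add
the frequencies, unite the configurations and merge the roots. Overlapping
atoms can be given a common center, because \eqref{E:blur} shows that the
change of phase is an amplitude. If the resulting atom has
$|\xi|\lesssim1/h_x$, it becomes a tail, and its root becomes an ordinary
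cluster. Thus $\N_j(\T_1,\dots,\T_j)$ has the asserted form.

Now apply $\L^{-1}$ to each term. A term whose support meets $t=0$ has
\[
|\tau|+|\xi|^{3/2}\lesssim\mu^6+1/h_t\lesssim1/h_t .
\]
So the elliptic inversions of Lemma \ref{L:elliptic} are applied only away from
$t=0$, and they respect the initial condition. That lemma handles tails, and
atoms whose labels are not waves. For the latter, \eqref{E:adm} and
\eqref{E:blur}, applied to the root, give $\beta\lesssim1/h_t$ and
$|\xi|\gg1/h_x\gtrsim\mu^{-1/2}$. If the label is a wave, we use Lemmas
\ref{L:interaction} and \ref{L:prop}. Each resulting atom has its own label as
its configuration, attached to the whole tree. The claim follows.

Let $\chi\in C_c^\infty(\R)$. Suppose an admissible wave has $t$ close to $t_0$
and $|x|\lesssim1$. By \eqref{E:adm} it has $|\xi|\gg\mu$, and therefore
\[
|\sigma|\approx|\xi|^{3/2}\gg d+\mu|\xi|^{1/2},
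\]
which is absurd. So no atom meets the support of $\chi$ at time $t_0$. Tails
and $\bar U$ are concentrated in $|\xi|\lesssim\mu$. The trees set aside
earlier are concentrated in $|\xi|\gtrsim\mu^4$. By Lemma \ref{L:trees},
\[
\|P_\nu(\chi U(t_0))\|_{L^2}\lesssim\mu^{320-8s}
\]
for dyadic $\nu$ comparable to $\mu^{1+C(s)\epsilon}$. Every large dyadic $\nu$
is of this form. For $\epsilon$ small in terms of $s$, we conclude that
$\chi U(t_0)\in H^{8s-321}$. Negative times follow by reversibility. \qed

\section{The limit to the gain}

Theorem \ref{T:limit} is proved. Four wave packets are made to collide on an
arbitrary smooth solution, and the wave which they send back is bounded from
below. A category argument completes the proof.

In this section $\bar U$ is a fixed solution which is a background at scale
$1$. The conventions of Section \ref{SS:conv} are used with the parameter
$\lambda$ in place of $\mu$. Exponents in factors $\lambda^C$ are absolute.
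Multiplicative constants may depend on everything except $\lambda$.

\subsection{Wave packets}
\begin{lemma}[Localization along a ray]\label{L:packet}
Let $\nu=|\xi_0|$ lie between two positive powers of $\lambda$. Let
$\tau_0^2=\nu^3$ and $\nu^{1/2}\le\delta\ll\nu$. Put
\[
y=x-x_*+\tfrac32(\tau_0/\xi_0)(t-t_*).
\]
Let $G$ be tempered. Suppose that $\p_t-i\tau_0$ and $\p_x-i\xi_0$ cost
$\nu^{1/2}\delta$ and $\delta$ on $G$, and that $G$ is concentrated in
$|y|\lesssim\varrho$, where $\varrho\ge1/\delta$. Let $\L W=G$, with $W=0$
near $t=t_*$.

Then the same costs hold on $W$. For any $\ell_0\ge(\nu^{1/2}\delta)^{-1}$, on
the interval $|t-t_*|\le\ell_0$ the function $W$ is concentrated in
$|y|\lesssim\varrho+\ell_0\delta\nu^{-1/2}$.
\end{lemma}

\begin{proof}
By Lemma \ref{L:energy}, $W$ is concentrated in $|\xi|\approx\nu$, so we drop
$\mathcal R$. The iterated commutators of $\p_t$ with $\L$ have order one. They
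cost $\nu\le\nu^{1/2}\delta$. Lemma \ref{L:energy}(a) and induction give the
cost of $\p_t-i\tau_0$.

Let $1\ll A\ll\nu/\delta$. On the set $A\delta\le|\xi-\xi_0|\le2A\delta$ we
have $|p(\tau_0,\xi)^{-1}|\le C(A\nu^{1/2}\delta)^{-1}$. The operator
$\L-p(\tau_0,D)$ costs $\nu^{1/2}\delta$, and it moves frequencies by $O(1)$.
For nested cutoffs $\chi,\tilde\chi$ in this set, \eqref{E:interp} gives
\[
\sup_t\|\chi(D)W\|\lesssim A^{-1}\sup_t\|\tilde\chi(D)W\|+O(\lambda^{-\infty}).
\]
By iteration $W$ is negligible on the middle part of the set. Take a frequency
cutoff which vanishes near $\xi_0$, equals one far from $\xi_0$, and varies
only in that middle part. Applied to $W$, it yields a solution with negligible
source, hence a negligible function. This gives the cost of $\p_x-i\xi_0$. In
particular $\L$ acts on $W$ as a differential operator.

Let $Y\gg\varrho+\ell_0\delta\nu^{-1/2}$. Let $\chi(y)$ vary at the scale $Y$,
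vanish for $|y|\le Y$, and equal one for $|y|\ge2Y$. Put $p_0=p(\tau_0,\xi_0)$.
By \eqref{E:euler},
\[
[\L,\chi]W=\frac{\chi'}{i\xi_0}(M_2p_0-p_0M_1)W
+O\Big(\frac{\delta}{\nu^{1/2}Y}\Big)\tilde\chi W ,
\]
where $\tilde\chi$ is a similar cutoff, equal to one on the support of $\chi$.
Since $\L-p_0$ costs $\nu^{1/2}\delta$, and $\tilde\chi G$ is negligible,
\[
\sup_t\Big\|\L\Big(\chi+\frac{\chi'}{i\xi_0}M_1\Big)W\Big\|
\lesssim\frac{\delta}{\nu^{1/2}Y}\sup_t\|\tilde\chi W\|+O(\lambda^{-\infty}).
\]
The suprema are over $|t-t_*|\le\ell_0$. By Lemma \ref{L:energy}(a),
\[
\sup_t\|\chi W\|\le\lambda^{-\epsilon}\sup_t\|\tilde\chi W\|
+O(\lambda^{-\infty}).
\]
Iteration finishes the proof.
\end{proof}

\subsection{The five-wave coefficient}
Given four complex solutions of $\L W_j=0$, define $W_I$ for
$I\subset\{1,2,3,4\}$ with $|I|\ge2$ by
\begin{equation}\label{E:hier}
\L W_I=G_I:=\sum D^nF(\bar U)(W_{I_1},\dots,W_{I_n}),\qquad W_I(0)=0 .
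\end{equation}
The sum runs over the partitions of $I$ into $n\ge2$ blocks. These functions
are the mixed Taylor coefficients of the flow.

For plane waves on the flat surface the same recursion is algebraic. Define
$(\tau_j,\xi_j)$, $1\le j\le5$, by \eqref{E:char} with
\[
(\iota_1,\dots,\iota_5)=(+,+,-,-,+).
\]
Let $\tau_I,\xi_I$ denote sums over $I$. At the point \eqref{E:char}, the right
and left null vectors of $p$ are
\[
e(\iota,r)=(1,-i\iota r)^T,\qquad e^*(\iota,r)=(-i\iota r,1).
\]
Put $u_j=e(\iota_j,r_j)$ and $u_I=p(\tau_I,\xi_I)^{-1}\hat G_I$. Here
$\hat G_I$ is the coefficient of the plane wave $G_I$ obtained by taking
$\bar U=0$ and $W_{I'}=u_{I'}e^{i(\tau_{I'}t+\xi_{I'}x)}$. On the resonant set
\begin{equation}\label{E:res}
\sum_{j=1}^5\iota_jr_j^2=\sum_{j=1}^5\iota_jr_j^3=0
\end{equation}
define
\[
\mathcal A(r)=e^*(-\iota_5,r_5)\,\hat G_{1234}.
\]

\begin{proposition}[Nonvanishing]\label{P:A}
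There exist $d^*\in\R^5$ arbitrarily close to $(3,-3,1,-1,-4)$, an integer
$m_0$, a number $c_0\ne0$, and real resonant points
\[
r^\eta=(1,1,1,1,0)+\eta d^*+o(\eta),
\]
with the following property. As $\eta\downarrow0$, we have
$\mathcal A(r)=\eta^{m_0}(c_0+o(1))$ at all real resonant points with
$r-r^\eta=o(\eta)$.
\end{proposition}

The proof is in Appendix \ref{A:five}. We fix $d^*$ once and for all.

\subsection{A collision}
\begin{proposition}[The returning wave]\label{P:collision}
Let $0<T_1<T_2<1$, let $\mathcal I$ be an open interval, and let
$0<\vartheta<1/100$. For all large $\lambda$ there are complex data
$g_1,\dots,g_4\in C_c^\infty(\{|\a|<\lambda^{3\vartheta}\})$ with mean zero,
and a function $\Psi\in C_c^\infty((T_1,T_2)\times\mathcal I)$, such that
\[
\|g_j\|_{X^m}\le C_m\lambda^{m+C},\qquad
\|\Psi\|_{L^\infty H^{-m}}\le C_m\lambda^{C-m/2}\qquad(m\ge0)
\]
and
\[
\Big|\iint f_{1234}\Psi\,d\a\,dt\Big|\ge1 .
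\]
Here $f_{1234}$ is the first component of $W_{1234}$, computed from
$W_j(0)=g_j$.
\end{proposition}

\begin{proof}
Shrink $(T_1,T_2)$ so that the image of $\mathcal I$ in the variable $x$
contains a fixed interval $\mathcal I'$ at all these times. Let $T_0$ be the
midpoint of $(T_1,T_2)$. Set
\[
\eta=\lambda^{-1/4+\vartheta},\quad R=\lambda^{3/4},\quad
\rho=\lambda^{-1/20},\quad t_*=|d_5^*|T_0\eta,\quad
x_*=\tfrac32\lambda^{1/2}t_* .
\]
Take $\epsilon$ small compared with $\vartheta$. Let
$\gamma=\varsigma\lambda^{-1/2}$, where $\varsigma\in[1-\eta,1]$ will be chosen
in Step 3.

\smallskip\noindent
\emph{Step 1: rescaling.} With $q_*=q(t_*,x_*)$, put
\[
t=t_*+\gamma^3t',\qquad x=x_*+q_*\gamma^3t'+\gamma^2x',\qquad
\varpi=\gamma^{-1}\varpi' .
\]
The functions to which we apply the equations below have high frequencies of
one sign. So each $\H$ may be replaced by a constant, with negligible error. We
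expand the coefficients at $(t_*,x_*)$ in powers of $\gamma$. This gives
$\L\sim\sum\gamma^n\L_n$, and similar series for the multilinear terms. The
operators in these series do not depend on $\gamma$, and their coefficients are
polynomials in $(t',x')$.

No negative powers of $\gamma$ occur, and the terms of order zero are those of
the flat surface. Indeed, \eqref{E:ww} is homogeneous when $\theta$, $w$,
$\p_\a$, $\p_t$ are given the weights $0,1,2,3$. Each term acquires $\gamma$ to
the power of the weight of its background factors. The factors of weight zero
are powers of $E$, and constant $E$ is removed by the passage to $x$ and
$\varpi$.

Count $t'$ and $x'$ as quantities of size $R$. Since
$\gamma^2R\le\lambda^{-1/4}$, the part of order $n$ in the Taylor series of a
coefficient has size at most $C\lambda^{-n/8}$. On frequencies between
$c\eta^2$ and $C$, we obtain
\begin{equation}\label{E:count}
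R\gamma^n\L_n\ \text{ has size at most }\ C_n\rho^n\qquad(n\ge1).
\end{equation}
To check this, note that the terms with $\kappa$, $B_{ii}$ and $B_{21}$ carry
the factors $\gamma^2$, $\gamma^3$ and $\gamma^4\eta^{-1}$ in the energy norm.
These factors suffice. The transport term is $\gamma(q-q_*)\p_{x'}$, and
$R\gamma\le\lambda^{1/4}$. Its part of order $n=3$ is small because
$|q_x(t_*,x_*)|\le Cx_*^{-3/2}\le C\lambda^{-3/8}$. Its part of order $n=4$
gives $R^2\gamma^4\le\lambda^{-1/2}$. For $n\ge5$ we have
$\lambda^{1/4-(n-1)/8}\le\rho^n$. In the same way, the multilinear terms of
order $n$ have size at most $C_n\lambda^C\rho^n$.

\smallskip\noindent
\emph{Step 2: the formal solution.} Let $\xi_j^\eta$ be the frequencies of
$r^\eta$. Put $\delta_j=\lambda^{-1/4}$ for $j\le4$, and
$\delta_5=\lambda^{-1/2}$. On $|\xi_j-\xi_j^\eta|\le\delta_j$ we have
$r_j-r_j^\eta=o(\eta)$, and we regard $\tau_j$ as a function of $\xi_j$. Let
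$\mathcal C_I$ be the class of finite sums of expressions
\[
(t'/R)^l\int e^{i(\tau_It'+\xi_Ix')}m(\xi)\prod_{j\in I}d\xi_j ,
\]
where $m$ is supported in these intervals. The size of such an expression is
measured by the seminorms $\sup|\prod(\delta_j\p_{\xi_j})^{l_j}m|$.

Products take $\mathcal C_I\times\mathcal C_{I'}$ to $\mathcal C_{I\cup I'}$
when $I$ and $I'$ are disjoint. Multiplication by $t'$ or $x'$ increases the
size by at most $CR$; for $x'$, integrate by parts in one frequency.

The operator $\L_0$ has a right inverse on $\mathcal C_I$ of size $CR$, for
$|I|\le3$. For $|I|=2,3$ we have
\[
\big||\tau_I|-|\xi_I|^{3/2}\big|\ge c\eta^2\ge c/R .
\]
Indeed, this gap is of order $1$ for pairs of equal sign, and of order $\eta$
for pairs of opposite sign. For $I=\{1,2,3\}$ it is
$3\eta^2|(d_1^*-d_3^*)(d_2^*-d_3^*)|+o(\eta^2)$, and the other triples are
alike. Its derivatives under $\delta_j\p_{\xi_j}$ are no larger than the gap
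itself. So we invert $p+\p_{t'}$ by a Neumann series, which terminates on
polynomials in $t'$. For $|I|=1$ we integrate the component along $e$ from
$t'=0$. We invert on the other eigenvector, where the gap is at least
$c\eta^3\ge c/R$.

Let $m_j\ge0$ be bump functions at the scales $\delta_j$, equal to one on the
middle halves of the intervals. We start from
\[
W_j^{(0)}=\int e^{i(\tau_jt'+\xi_jx')}u_jm_j\,d\xi_j,\qquad
\phi^{(0)}=\int e^{i(\tau_5t'+\xi_5x')}e^*(-\iota_5,r_5)^Tm_5\,d\xi_5 .
\]
Solve order by order the equations $\L W_j=0$ and $\L^T\phi=0$, and the
equations in \eqref{E:hier} for $|I|=2,3$, without initial conditions. By
\eqref{E:count}, the terms $\gamma^nW_I^{(n)}$ and $\gamma^n\phi^{(n)}$ have
size at most $C_n\lambda^C\rho^n$. Let $\tilde W_I$ and $\tilde\phi$ be the
sums over $n<J$. They solve their equations on $|t'|\le2R$, with errors
$O(\lambda^C\rho^J)$ in $X^{10}$.

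The group velocities of the first four packets differ by at least $c\eta$. If
$|I|\ge2$, integration by parts with $\p_{\xi_j}-\p_{\xi_{j'}}$ gains the
factor $(|t'|\eta\lambda^{-1/4})^{-1}$. So the elements of $\mathcal C_I$ that
occur are negligible, and decay rapidly in $t'$, for $|t'|\ge R$.

\smallskip\noindent
\emph{Step 3: the size of the emitted wave.} Let $\tilde G_{1234}$ be formed
from the $\tilde W_I$. In its pairing with $\tilde\phi$, any $\H$ which acts on
a product of all four packets may be transposed onto $\tilde\phi$. So it, too,
acts as a constant. After a normalization of $\tilde\phi$ by a power of
$\gamma$,
\[
\iint_{|t'|\le R}\tilde G_{1234}\cdot\tilde\phi\,dx\,dt
=P(\varsigma)+O(\lambda^C\rho^J),\qquad
P(\varsigma)=\sum_{n<J}a_n\varsigma^n .
\]
The $a_n$ do not depend on $\varsigma$, and $|a_n|\le C_n\lambda^C\rho^n$. In
$a_0$ the time integral may be extended to $\R$. With $\delta_0$ the Dirac
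mass,
\[
a_0=4\pi^2\int\delta_0\Big(\sum\xi_j\Big)\delta_0\Big(\sum\tau_j\Big)
\mathcal A\prod_{j=1}^5m_j\,d\xi_j+O(\lambda^{-\infty}).
\]
The two constraints determine $\xi_1,\xi_2$, with a Jacobian of order $\eta$.
If $\xi_3,\xi_4,\xi_5$ stay within $c\lambda^{-1/2}$ of their centers, then all
the $m_j$ equal one. So the measure has mass at least $c\lambda^{-3/2}$.
Proposition \ref{P:A} gives $|a_0|\ge\lambda^{-C}$.

The corrections $a_n$ might exceed $a_0$, and this is why $\varsigma$ was left
free. Lagrange interpolation at $n$ equally spaced points of $[1-\eta,1]$ gives
\[
|a_0|=|P(0)|\le C_n\eta^{-n}\max_{[1-\eta,1]}|P|+\max_{[0,1]}|P^{(n)}| .
\]
The last term is at most $C_J\lambda^C\rho^n$. Fix an absolute $n$ for which it
is $o(|a_0|)$. Then some $\varsigma\in[1-\eta,1]$ satisfies
\begin{equation}\label{E:lower}
|P(\varsigma)|\ge\lambda^{-C_1},
\end{equation}
where $C_1$ is absolute and independent of $J$. Fix an absolute $J$ so large
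that all the errors $O(\lambda^C\rho^J)$ in this proof are $o(\lambda^{-C_1})$,
and then fix such a $\varsigma$.

\smallskip\noindent
\emph{Step 4: continuation away from the collision.} Let $\chi(t')$ equal one
for $|t'|\le R$ and vanish for $|t'|\ge2R$. Subtract from $\chi\tilde W_j$ the
solution with source $[\L,\chi]\tilde W_j$ which vanishes for $|t'|\le R$. Call
the result $W_j'$. Define $\phi$ from $\tilde\phi$ in the same way. These
functions solve their equations on $[0,1]$, up to $O(\lambda^C\rho^J)$.

We apply Lemma \ref{L:packet} with $\varrho=\lambda^{-1/2}$; its hypotheses
follow by integration by parts in $\xi_j$. For $j\le4$ we have
$\nu\approx\lambda$ and $\delta=\lambda^{3/4}$. For $|t'|\ge R$, the function
$W_j'$ is concentrated within $O(|t-t_*|\lambda^{1/4})$ of the ray
\[
x=x_*+\tfrac32\gamma^{-1}r_j^\eta(t-t_*).
\]
These rays are at least $c|t-t_*|\lambda^{1/4+\vartheta}$ apart. So all
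products of two packets are negligible for $|t'|\ge R$. At $t=0$ the rays lie
in $|x|\le C\eta x_*\le C\lambda^{2\vartheta}$.

Define $g_j$ by returning $W_j'(0)$ to the original variables, cutting it off
to $|\a|<\lambda^{3\vartheta}$, and removing its mean with a fixed bump
function. Both changes are negligible, and the bounds for $g_j$ follow. The
functions $W_j'$ and $\chi\tilde W_I$, for $|I|=2,3$, solve the hierarchy
\eqref{E:hier} up to $O(\lambda^C\rho^J)$. By Lemma \ref{L:energy} they agree
with the exact $W_I$ to this accuracy. Hence $G_{1234}$ equals
$\mathbf 1_{|t'|\le R}\tilde G_{1234}$ to the same accuracy. By duality,
\begin{equation}\label{E:pair}
\int W_{1234}\cdot\phi\,dx\Big|_{t=T_1}=P(\varsigma)+O(\lambda^C\rho^J).
\end{equation}

\smallskip\noindent
\emph{Step 5: observation.} For $\phi$ we have
$\nu\approx\eta^2\lambda=\lambda^{1/2+2\vartheta}$ and $\delta=\lambda^{1/2}$.
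By Lemma \ref{L:packet} it is concentrated within $O(\lambda^{1/4-\vartheta})$
of the ray
\[
x=\tfrac32|d_5^*|\lambda^{1/4+\vartheta}(T_0-t+o(1)).
\]
So it lies to the right of $\mathcal I'$ near $t=T_1$, and to the left near
$t=T_2$. Let $\chi_1(x)$ rise from $0$ to $1$ inside $\mathcal I'$. Duality
with $\chi_1\phi$ on $[T_1,T_2]$ shows that \eqref{E:pair} equals
\[
\iint W_{1234}\cdot[\L^T,\chi_1]\phi\,dx\,dt+O(\lambda^C\rho^J).
\]
The function $[\L^T,\chi_1]\phi$ is concentrated in a compact part of
$(T_1,T_2)\times\mathcal I'$, at frequencies $\approx\nu$.

By a Neumann series we may write its second component as $(|D|-\kappa)\phi'$,
where $\phi'$ is concentrated in the same way. The first row of \eqref{E:L}
then converts the pairing with $\varpi_{1234}$ into a pairing with $f_{1234}$.
Return to the variable $\a$, remove the negligible part of the test function
outside $(T_1,T_2)\times\mathcal I$, and multiply by $2\lambda^{C_1}$. This
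yields $\Psi$. The lower bound follows from \eqref{E:lower}. The bound in
$H^{-m}$ follows from $\nu\gg\lambda^{1/2}$.
\end{proof}

\subsection{Proof of Theorem \ref{T:limit}}
Choose $\mathcal B$ so that Theorem \ref{T:lwp} applies, with uniform bounds in
$X^s$. Let $m=8s+C_2$, where $C_2$ is a large absolute constant. For an
interval $\mathcal I$ with rational endpoints and for $n\in\mathbb N$, consider
\[
\{(U_0,t)\in\mathcal B\times(0,1):\ \|\theta(t)\|_{H^m(\mathcal I)}\le n\}.
\]
This set is relatively closed, because $\theta(t)$ is continuous in $L^2$ as a
function of $(U_0,t)$, by Lemma \ref{L:stab}(a). We show that its interior is
empty. The theorem then follows from the theorems of Baire and
Kuratowski--Ulam.

Suppose that the set contains
\[
\{U_0:\|\jp\a^k(U_0-\bar U_0)\|_{X^s}<c\}\times(T_1,T_2).
\]
By density we may take $\bar U_0\in C_c^\infty$. Its solution $\bar U$ is a
background at scale $1$, by Theorem \ref{T:lwp} and Lemma \ref{L:stab}(b).
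Apply Proposition \ref{P:collision} with $3\vartheta k\le1$. Put
$\mathfrak a=\lambda^{-s-C-2}$, with $C$ as in that proposition. For large
$\lambda$, all the data
\[
\bar U_0+\mathfrak a\sum_{j=1}^4\big(\zeta_jg_j+\overline{\zeta_jg_j}\big),
\qquad|\zeta_j|=1,
\]
lie in the neighborhood above. Let $\theta^\zeta$ be the corresponding tangent
angles.

The formal Taylor polynomial of degree four in $\mathfrak a$ solves
\eqref{E:ww} up to $O(\mathfrak a^5\lambda^C)$. By Lemma \ref{L:stab}(a) it
approximates the solution to the same accuracy. Multiply by
$\overline{\zeta_1\zeta_2\zeta_3\zeta_4}$ and average over $\zeta$. Only the
term $\mathfrak a^4W_{1234}$ of the polynomial survives. Hence
\[
\mathfrak a^4\le\sup_\zeta\Big|\iint\theta^\zeta\Psi\,d\a\,dt\Big|
+O(\mathfrak a^5\lambda^C)
\lesssim\lambda^{C-m/2}+\mathfrak a^5\lambda^C .
\]
If $s_1$ and $C_2$ are large, this is false as $\lambda\to\infty$. \qed

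\appendix

\section{Nonvanishing of the five-wave coefficient}\label{A:five}

Proposition \ref{P:A} is proved. Only the quadratic terms of \eqref{E:ww} need
to be computed.

\subsection*{The resonant set}
Put $r_j=1+\eta d_j$ for $j\le4$, and $r_5=\eta d_5$. For $\eta\neq0$ the
equations \eqref{E:res} are equivalent to
\[
\sum_{j\le4}\iota_j(2d_j+\eta d_j^2)+\eta d_5^2=0,\qquad
\sum_{j\le4}\iota_j(3d_j^2+2\eta d_j^3)=3d_5^2-2\eta d_5^3 .
\]
They hold at $\eta=0$, $d=(3,-3,1,-1,-4)$, where the Jacobian in $(d_1,d_2)$ is
invertible. So near this point $d_1,d_2$ are real analytic functions of
$(\eta,d_3,d_4,d_5)$.

For small $\eta>0$ the signs $\iota_I$ of the $\xi_I$ are constant on this set.
In particular
\[
\iota_{13}=\iota_{14}=+,\qquad\iota_{23}=\iota_{24}=-,\qquad\iota_{j5}=\iota_j .
\]
Freeze these signs in every $\H$ and $|D|$. Then $\mathcal A$ becomes a
rational function of $r$. Its denominators are among the polynomials
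\[
\Delta_I=\tau_I^2-\iota_I\xi_I^3=-\det p(\tau_I,\xi_I),
\]
and each occurs at most once in any term. On \eqref{E:res} a triple has the
same $\Delta$ as the complementary pair. Hence
$\mathcal P=\mathcal A\prod_{j<j'}\Delta_{jj'}$ is given there by a polynomial.

It suffices to show that $\mathcal P$ does not vanish identically on the
parametrized set. Indeed, $\mathcal A$ is then a nonzero meromorphic function
of $(\eta,d_3,d_4,d_5)$. It equals $\eta^{m_0}$ times a quotient of analytic
functions, neither of which vanishes identically at $\eta=0$. We choose $d^*$
to be a real point at which both are nonzero.

The complex cone $\mathcal V$ defined by \eqref{E:res} is irreducible. To see
this, note that the gradients of the two equations are dependent only where all
the nonzero $r_j$ are equal. These are finitely many points of $\mathbb P^4$.
By Bertini's theorem, a generic hyperplane section is a smooth complete
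intersection curve. Such a curve is connected, hence irreducible. Every
component of the surface meets the hyperplane in a curve, so there is only one
component.

For fixed $\eta\ne0$, complex values of $(d_3,d_4,d_5)$ parametrize an open
subset of $\mathcal V$. So it is enough to find one point of $\mathcal V$ at
which $\mathcal P\ne0$.

\subsection*{A double pole}
Let $\omega=-1+i/\sqrt2$. Then $|\omega|^2=\frac32$ and
\[
\omega^2+\bar\omega^2=\omega^3+\bar\omega^3=1 .
\]
It follows that
\[
r^\circ=(\omega,\omega,\omega^2,1,\bar\omega^2)\in\mathcal V .
\]

For a pair with equal signs and parameters $\mathsf a,\mathsf b$,
\[
\Delta=-\mathsf a^2\mathsf b^2(3\mathsf a^2-2\mathsf a\mathsf b+3\mathsf b^2).
\]
If $\mathsf a\mathsf b\neq0$, this vanishes only when $\mathsf a/\mathsf b$ is
nonreal and of modulus one. At $r^\circ$ the pairs $12$, $34$, $15$, $25$ have
the ratios $1$, $\omega^2$, $\omega/\bar\omega^2$, $\omega/\bar\omega^2$. So
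their $\Delta$ are nonzero.

For a pair with opposite signs, let $\mathsf c$ be the parameter of the member
whose sign is that of the sum, and let $\mathsf a$ be the other. Then
\[
\Delta=\mathsf a^2(\mathsf c-\mathsf a)^2
(3\mathsf c^2+4\mathsf a\mathsf c+2\mathsf a^2).
\]
This vanishes exactly when $\mathsf a/\mathsf c\in\{0,1,\omega,\bar\omega\}$.
At $r^\circ$ the ratios are as follows.
\[
\begin{array}{c|cccccc}
\text{pair}&13&24&14&23&35&45\\ \hline
\mathsf a/\mathsf c&\omega&\omega&1/\omega&1/\omega&
\bar\omega^2/\omega^2&\bar\omega^2
\end{array}
\]
So $\Delta_{13}$ and $\Delta_{24}$ vanish, and the other eight do not.

The only term of $\hat G_{1234}$ that has both of these denominators is
$D^2F(0)(u_{13},u_{24})$. At a characteristic point the adjugate of $p$ is
$r^2ee^*$. Hence $\mathcal P(r^\circ)$ is a nonzero multiple of the product of
three factors $e^*D^2F(0)(e,e)$. They belong to the interactions
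\[
(1,3)\to13,\qquad(4,2)\to24,\qquad(24,13)\to1234 .
\]
In each of them the inputs have parameters $(\iota,\mathsf c)$ and
$(-\iota,\mathsf a)$, and the output has $(\iota,\mathsf b)$, where
$\mathsf a=\omega\mathsf c$ and $\mathsf b=\bar\omega\mathsf c$. The values of
$(\iota,\mathsf c)$ are $(+,\omega)$, $(-,1)$ and $(-,\bar\omega)$.

\subsection*{The three-wave factor}
The quadratic part of $F$ is
\[
\Big(-2(\ell\tilde w)_\a+\tilde w\ell_\a-w\theta_\a,\quad
\big(-\ell\theta_\a+\tfrac12\tilde w^2-\tfrac32w^2\big)_\a\Big).
\]
Take $\iota=+$. The two inputs have frequencies $\mathsf c^2$ and
$-\mathsf a^2$, and
\[
(\theta,\ell,w,\tilde w)=(1,-i,-i\mathsf c,-\mathsf c)
\quad\text{and}\quad(1,i,i\mathsf a,-\mathsf a).
\]
The contributions of $\tilde w\ell_\a$ and $w\theta_\a$ cancel. Since
$\mathsf c^2-\mathsf a^2=\mathsf b^2$, we obtain
\[
D^2F(0)(e,e)=\big(2\mathsf b^2(\mathsf a-\mathsf c),\
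i\mathsf b^2(\mathsf a-\mathsf c)^2\big)^T .
\]
Apply $e^*=(-i\mathsf b,1)$ and use $\mathsf a+\mathsf b=-2\mathsf c$. The
result is
\[
i\mathsf b^2(\mathsf a-\mathsf c)(\mathsf a-\mathsf c-2\mathsf b)
=3i\mathsf b^2(\mathsf a^2-\mathsf c^2)=-3i\mathsf b^4\neq0 .
\]
For $\iota=-$ the same computation, with $i$ replaced by $-i$, gives
$3i\mathsf b^4$. Thus $\mathcal P(r^\circ)\neq0$. \qed

\end{document}
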